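\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}

\title{The exact solution of the Erd\H{o}s--Rademacher problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Overview.}
The Erd\H{o}s--Rademacher problem asks for $g_r(n,e)$, the least number of $r$-cliques in a graph with $n$ vertices and $e$ edges. Lov\'asz and Simonovits conjectured the answer in 1975. The asymptotic form of their conjecture is the clique density theorem of Razborov, Nikiforov and Reiher. The exact form was known for large $n$ in two main ranges: slightly above a Tur\'an number, and for triangles when the edge density stays away from~$1$.

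Here the conjecture is proved for all $r$, $n$ and $e$. The proof is an induction that needs no asymptotic or stability theorem. Its main step deletes the non-neighbours of a vertex that maximises a certain ratio.

\medskip
\noindent\textbf{Abstract.}
We determine the minimum number of $r$-cliques in a graph with $n$ vertices and $e$ edges, for all $r$, $n$ and $e$. This proves the Lov\'asz--Simonovits conjecture, with no assumption that $n$ is large. Whenever the minimum is positive we also find all graphs attaining it, confirming conjectures of Liu, Pikhurko and Staden ($r=3$) and of Liu and Pikhurko ($r\ge4$).

\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 05C35

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T_q(n)$ be the complete $q$-partite graph on $n$ vertices with parts as equal as possible, and let $t_q(n)$ be its number of edges. An \emph{$(n,e)$-graph} has $n$ vertices and $e$ edges, and $K_r(G)$ is the number of $r$-cliques in $G$. By Tur\'an's theorem~\cite{Turan}, the function
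\[
g_r(n,e):=\min\{K_r(G): G\text{ is an $(n,e)$-graph}\}
\]
is positive exactly when $e>t_{r-1}(n)$. Rademacher found $g_3(n,t_2(n)+1)$ in 1941, and Erd\H{o}s~\cite{Erdos55} raised the general question. The following construction gives an upper bound. We describe it as in~\cite{LPS,LP}.

\begin{definition}[The graph $H^*$ and the function $h_s$]\label{def:H}
For $1\le e\le\binom n2$, let $k=k(n,e)$ be the least integer with $e\le t_k(n)$. Let $a_k$ be the least positive integer $a$ with $a(n-a)+t_{k-1}(n-a)\ge e$, and let $a_1\ge\dots\ge a_{k-1}$ be the part sizes of $T_{k-1}(n-a_k)$. Put $m^*:=\sum_{i<j}a_ia_j-e$.

To form $H^*(n,e)$, take the complete partite graph with parts $A_1,\dots,A_k$ of sizes $a_1,\dots,a_k$, and delete $m^*$ edges joining one vertex of $A_k$ to $A_{k-1}$. Let $H^*(n,0)$ be edgeless. Put $h_s(n,e):=K_s(H^*(n,e))$.
\end{definition}

Moving a vertex from $A_k$ to $A_{k-1}$ loses $a_{k-1}-a_k+1$ edges. So the minimality of $k$ and $a_k$ gives
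\begin{equation}\label{eq:mstar}
0\le m^*\le a_{k-1}-a_k.
\end{equation}
Lov\'asz and Simonovits~\cite{LS76,LS83} conjectured that, for large $n$, some extremal graph is a complete partite graph with a triangle-free graph added inside one part. By \cite[Theorem~1.1]{LP}, this amounts to the following.

\begin{conjecture}[\cite{LS76,LS83}]\label{conj:LS}
For each $r\ge3$ and all sufficiently large $n$, we have $g_r(n,e)=h_r(n,e)$ for every $e\le\binom n2$.
\end{conjecture}

After work of Goodman~\cite{Goodman}, Bollob\'as~\cite{Bollobas}, Fisher~\cite{Fisher} and others, the estimate $g_r(n,e)=h_r(n,e)+o(n^r)$ was proved by Razborov~\cite{Razborov} for $r=3$, by Nikiforov~\cite{Nikiforov} for $r=4$, and by Reiher~\cite{Reiher} in general. The almost extremal graphs were described in~\cite{PR,KLPS}. Recently, Ma, Wang and Zhu~\cite{MWZ} and Li, Liu and Zhang~\cite{LLZ} solved the asymptotic problem in which the number of $s$-cliques is prescribed instead of the number of edges.

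Much less was known about the exact value. Lov\'asz and Simonovits~\cite{LS83} proved their conjecture for $t_{k-1}(n)<e\le t_{k-1}(n)+\alpha n^2$, where $k$ is fixed and $\alpha=\alpha(r,k)>0$ is small. The strongest result for triangles is due to Liu, Pikhurko and Staden. It involves the following families, which we take up to isomorphism.

\begin{definition}[Families $\cH_0^*$, $\cH_1^*$ and $\cH_2^*$, \cite{LPS}]\label{def:fam}
Use the notation of Definition~\ref{def:H}.
\begin{itemize}
\item To form a member of $\cH_1^*(n,e)$, let $i=k-1$, or choose any $i\le k-1$ if $m^*=0$. In the complete partite graph on $A_1,\dots,A_k$, replace the graph on $A_i\cup A_k$ by any triangle-free graph with $a_ia_k-m^*$ edges.
\item $\cH_0^*(n,e)$ consists of $\cH_1^*(n,e)$ and, if $a_k=1$, the following graphs. Take $K_{a_1,\dots,a_{k-2},a_{k-1}+1}$ and put triangle-free graphs, with $a_{k-1}-m^*$ edges in total, into its parts of size $a_{k-1}+1$.
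\item $\cH_2^*(n,e)$ consists of the $k$-partite members of $\cH_1^*(n,e)$ and the following graphs. Take $K_{a_1,\dots,a_k}$; if $m^*=0$ and $a_1\ge a_k+2$, one may instead take $K_{a_2,\dots,a_{k-1},a_1-1,a_k+1}$. Delete edges until $e$ remain. Each deleted edge must join the last part to another part of the same size as the $(k-1)$st, and each vertex of the last part may lose edges to only one part.
\end{itemize}
Put $\cH^*(n,e):=\cH_0^*(n,e)\cup\cH_2^*(n,e)$.
\end{definition}

\begin{theorem}[\cite{LPS}]\label{thm:LPS}
If $\varepsilon>0$, $n\ge n_0(\varepsilon)$ and $1\le e\le\binom n2-\varepsilon n^2$, then $g_3(n,e)=h_3(n,e)$, and the extremal graphs are the members of $\cH^*(n,e)$.
\end{theorem}

It was conjectured in~\cite{LPS} that both conclusions hold for all $n$ and $e$. For $r\ge4$, large $n$ and $e>t_{r-1}(n)$, X.~Liu and Pikhurko \cite[Conjecture~1.3]{LP} conjectured that the extremal family is $\cH_1^*(n,e)\cup\cH_2^*(n,e)$. We prove these two conjectures and Conjecture~\ref{conj:LS}, for every $n$.

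\begin{theorem}\label{thm:main}
For all $r\ge3$, $n\ge1$ and $0\le e\le\binom n2$, we have $g_r(n,e)=h_r(n,e)$.
\end{theorem}

\begin{theorem}\label{thm:ext}
Let $r\ge3$ and $t_{r-1}(n)<e\le\binom n2$. The family of $(n,e)$-graphs with exactly $g_r(n,e)$ copies of $K_r$ is $\cH_0^*(n,e)\cup\cH_2^*(n,e)$ if $r=3$, and $\cH_1^*(n,e)\cup\cH_2^*(n,e)$ if $r\ge4$.
\end{theorem}

For $e\le t_{r-1}(n)$, the extremal graphs are simply the $K_r$-free ones. The proof of Theorem~\ref{thm:main} is self-contained. For Theorem~\ref{thm:ext} we also use results of~\cite{LPS,LP} on the restricted families, stated as Proposition~\ref{prop:known}.

\subsection{Organisation of the paper}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:sketch} explains the idea. Section~\ref{sec:tools} studies the function $h_s$. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:initial} and~\ref{sec:finish}, and Theorem~\ref{thm:ext} in Section~\ref{sec:ext}. Section~\ref{sec:remarks} contains some remarks.

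\section{Notation}\label{sec:notation}

We write $|H|$ and $e(H)$ for the order and size of a graph $H$, and set $K_0(H)=1$ and $K_s(H)=0$ for $s<0$. The neighbourhood and degree of a vertex $u$ are $N(u)$ and $d(u)$, and $d(u,Y):=|N(u)\cap Y|$. A vertex set is identified with the subgraph that it induces, as in $e(Y)$ and $K_s(Y)$. For real $x$, let $x_+:=\max\{x,0\}$ and $x_-:=\max\{-x,0\}$.

Parts of Tur\'an graphs may be empty, and $T_0(0)$ has no vertices. Note that $H^*(n,t_q(n))=T_q(n)$. We use freely the elementary fact that $T_q(n)$ has the most $s$-cliques among $q$-partite graphs on at most $n$ vertices. The inequality $K_s(H)\ge h_s(|H|,e(H))$ is trivial for $s\le2$, and we regard these cases as part of Theorem~\ref{thm:main}.

\section{Sketch of the proof of Theorem~\ref{thm:main}}\label{sec:sketch}

Consider the case $r=k=3$. We look for an integer $\beta\ge a_1-1$ with
\[
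K_3(G)\ge\beta\bigl(e-\beta(n-\beta)\bigr).
\]
The right-hand side counts the triangles in the join of an independent $\beta$-set and a triangle-free graph. We compare each neighbourhood with a complete bipartite graph that has a part of size $\beta$, by putting
\[
\eta_u:=\beta(d(u)-\beta)-e(N(u)),\qquad z_u:=2\beta+1-d(u).
\]
Increasing $\beta$ by one decreases $\eta_u$ by $z_u$. Unless deleting an edge or a vertex already completes the induction, we can choose $\beta$ so that every edge lies in at most $\beta$ triangles and $0\le\max_u\eta_u/z_u<1$.

Let $v$ attain this maximum, and delete the vertices outside $N(v)$ one at a time. The choice of $v$ bounds every $\eta_u$ by a linear function of $d(u)$, so the bounds can be summed. This gives the required inequality up to an error of at most $z_v/4$.

To remove the error, consider the set $X$ of neighbours of $v$ that miss some vertex outside $N(v)$. An edge inside $X$ would lie in so many triangles that $N(v)$ would violate the induction hypothesis. If $X$ is independent, a direct count finishes the proof. All these choices depend only on edges and triangles, and the same choices work for every $r$.

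Splitting a graph into the neighbourhood of a vertex and the rest goes back to the proofs of Tur\'an's theorem by Zykov~\cite{Zykov} and Erd\H{o}s~\cite{Erdos70}. Bounding the number of cliques on an edge and applying induction inside neighbourhoods are central to~\cite{Razborov,Reiher}. The quantity $\eta_u$ is an integer analogue of the function $f$ in \cite[Section~6]{LPS}. In our proof, the maximal ratio takes the place of the variational conditions on vertices used in those papers.

\section{Preliminary tools}\label{sec:tools}

\subsection{Linear pieces of the function $h_s$}
A \emph{level} is a pair of integers $(q,\mu)$ with $q\ge1$ and $\mu\ge0$. At this level define
\begin{gather*}
c:=\lfloor\mu/q\rfloor,\qquad \tau_s:=K_s(T_q(\mu)),\qquad \pi_s:=K_s(T_{q-1}(\mu-c)),\\
\ell_s(d):=\tau_s+(d-\mu)\tau_{s-1},\qquad z(d):=\mu+c+1-d.
\end{gather*}
For $d\ge\mu$, the number $\ell_s(d)$ counts the $s$-cliques in the join of $T_q(\mu)$ and an independent set of size $d-\mu$. For a graph $H$, put
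\[
\eta(H):=\ell_2(|H|)-e(H),\qquad z(H):=z(|H|).
\]
When necessary, the level is shown as a superscript. Both $\tau_s$ and $\pi_s$ are non-decreasing in $\mu$. We have $\tau_s=\pi_s+c\pi_{s-1}$ and $\tau_s^{q,\mu+1}=\tau_s+\pi_{s-1}$. Hence
\begin{equation}\label{eq:shift}
\ell_s^{q,\mu+1}(d)=\ell_s(d)-z(d)\pi_{s-2},\qquad \eta^{q,\mu+1}(H)=\eta(H)-z(H).
\end{equation}

\begin{lemma}\label{lem:h}
Let $s\ge2$.
\begin{itemize}
\item[(i)] If $q\le\mu<d$ and $0\le j\le z(d)$, then $h_s(d,\ell_2(d)-j)=\ell_s(d)-j\pi_{s-2}$.
\item[(ii)] In the notation of Definition~\ref{def:H}, we have $h_s(n,e)-h_s(n,e-1)=K_{s-2}(K_{a_1,\dots,a_{k-2}})$. This is positive if $s\le k$, and it is at most $\pi_{s-2}^{q,n}$ if $e\le t_q(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose first that $j<z(d)$. By~\eqref{eq:shift}, the function $a(d-a)+t_q(d-a)=\ell_2^{q,d-a}(d)$ increases strictly for $0\le a\le d-\mu$. It starts at $t_q(d)$, and its last two values are $\ell_2(d)-z(d)$ and $\ell_2(d)$. So the pair $(d,\ell_2(d)-j)$ has $k=q+1$, $a_k=d-\mu$ and $m^*=j$, which gives the formula. If $j=z(d)$, then~\eqref{eq:shift} reduces the claim to the case $j=0$ at level $(q,\mu+1)$, or, when $d=\mu+1$, to $H^*(d,t_q(d))=T_q(d)$.

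(ii) By~\eqref{eq:mstar} we may apply (i) at level $(k-1,n-a_k)$ with $j=m^*$ and $j=m^*+1$. This gives the formula. For the upper bound, note that $k\le q$ and $a_{k-1}+a_k\ge a_1\ge n/q$.
\end{proof}

We will mostly use the induction hypothesis in the following form.

\begin{lemma}\label{lem:key}
Let $\mu\ge q$ and $s\ge2$. Let $H$ be a graph of order $d$ with $z(H)\ge0$ and $K_s(H)\ge h_s(d,e(H))$.
\begin{itemize}
\item[(i)] If $j$ is an integer with $\eta(H)_+\le j\le z(H)$, then $K_s(H)\ge\ell_s(d)-j\pi_{s-2}$.
\item[(ii)] If $\eta(H)<0$ and $s\le q+1$, then $K_s(H)>\ell_s(d)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $d>\mu$, part (i) follows from Lemma~\ref{lem:h}. For $\mu\ge d$ we prove it for all $j\ge\eta(H)_+$, without assuming $\mu\ge q$, by induction on $\mu$. The case $\mu=d$ follows from Lemma~\ref{lem:h}(ii). If $j\ge\eta^{q,\mu+1}(H)_+$, then the statement for $\mu$ and~\eqref{eq:shift} give
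\[
K_s(H)\ge\ell_s(d)-(j+z(d))\pi_{s-2}\ge\ell_s^{q,\mu+1}(d)-j\pi_{s-2}^{q,\mu+1}.
\]

For $d\ge\mu$, part (ii) holds because $\ell_s(d)=h_s(d,\ell_2(d))$ and $\ell_2(d)\ge t_q(d)$, while $h_s(d,\cdot)$ increases strictly from $t_q(d)$ on. For $d<\mu$, use the statement just proved at level $(q,\mu-1)$ with $j=z^{q,\mu-1}(d)-1$. It gives $K_s(H)\ge\ell_s(d)+\pi_{s-2}^{q,\mu-1}$. The last term is positive since $\mu\ge q\ge s-1$.
\end{proof}

\subsection{A potential function}
Given $r\ge3$ and a level, define
\[
\Lambda(H):=\ell_r(|H|)-\eta(H)\tau_{r-2}-K_r(H),\qquad \psi(H):=\ell_{r-1}(|H|)-K_{r-1}(H).
\]
Then $\Lambda(H)+K_r(H)$ depends only on $|H|$ and $e(H)$, and $\Lambda$ vanishes on the join of $T_q(\mu)$ with any triangle-free graph. The definitions and~\eqref{eq:shift} give
\begin{align}
\Lambda(H)&=\Lambda(H-u)+\psi(N_H(u))\qquad\text{for }u\in V(H),\label{eq:del}\\
\Lambda^{q,\mu+1}(H)&=\Lambda(H)+\pi_{r-3}\bigl((c+1)z(H)-\eta(H)\bigr).\label{eq:next}
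\end{align}
For $q\ge2$ we have $\ell_s(d)=\ell_s^{q-1,\mu-c}(d)+c(d-\mu)\pi_{s-2}$, and so
\begin{equation}\label{eq:two}
\Lambda^{q-1,\mu-c}(H)=\ell_r(|H|)-\eta(H)\pi_{r-2}-K_r(H).
\end{equation}

\section{Initial steps in the proof of Theorem~\ref{thm:main}}\label{sec:initial}

Let $G$ be an $(n,e)$-graph with vertex set $V$, and use the notation of Definition~\ref{def:H}. We may assume that $3\le r\le k$, as otherwise $h_r(n,e)=0$. From now on, a single superscript $\mu$ refers to the level $(k-2,\mu)$. Put
\[
\beta^*:=a_1+\dots+a_{k-2}.
\]
Call an edge \emph{heavy} if the common neighbourhood $W$ of its ends satisfies $|W|\ge\beta^*$ and $e(W)\ge t_{k-2}(|W|)$.

\begin{proposition}\label{prop:main}
Suppose that Theorem~\ref{thm:main} holds, for all clique sizes, for graphs with fewer than $n$ vertices. If $G$ has no heavy edge and $K_r(G)\le h_r(n,e)$, then $K_r(G)=h_r(n,e)$.
\end{proposition}

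\subsection{The proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:main}}
We use induction on $n$, and for fixed $n$ on $e$. By the proposition we may assume that $G$ has a heavy edge $xx'$, with common neighbourhood $W$. By induction and Lemma~\ref{lem:h}(ii),
\begin{equation}\label{eq:heavy}
K_r(G)=K_r(G-xx')+K_{r-2}(W)\ge h_r(n,e-1)+\tau_{r-2}^{|W|}\ge h_r(n,e-1)+\tau_{r-2}^{\beta^*}=h_r(n,e).
\end{equation}
This proves the theorem.\qed

\subsection{Choosing the level}
We assume the hypotheses of Proposition~\ref{prop:main} until the end of Section~\ref{sec:finish}. In particular, the inequality $K_s(H)\ge h_s(|H|,e(H))$ required by Lemma~\ref{lem:key} holds whenever $|H|<n$. For $u\in V$, write $\eta_u^\mu:=\eta^\mu(N(u))$ and $z_u^\mu:=z^\mu(d(u))$.

\begin{lemma}\label{lem:beta}
There is an integer $\beta\ge k-2$, depending on $G$ but not on $r$, with the following properties.
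\begin{itemize}
\item[(i)] Every edge lies in at most $\beta$ triangles.
\item[(ii)] Every $u\in V$ has $z_u^\beta\ge1$ and $\eta_u^\beta<z_u^\beta$, and some $u\in V$ has $\eta_u^\beta\ge0$.
\item[(iii)] We have $\min\{\Lambda^\beta(G),\Lambda^{\beta+1}(G)\}\ge h_r(n,e)-K_r(G)$, with equality if and only if $\beta\le\beta^*$. This remains true if $r$ is replaced by $3$.
\end{itemize}
\end{lemma}

\begin{proof}
If $x$ has maximum degree $\mu$ in a graph $H$, then summing degrees outside $N_H(x)$ gives
\begin{equation}\label{eq:maxdeg}
e(H)\le e(N_H(x))+\mu(|H|-\mu).
\end{equation}
Let $\mu(u)$ be the maximum degree of $G[N(u)]$, or $0$ if $u$ is isolated. As no edge is heavy, \eqref{eq:maxdeg} shows that
\begin{equation}\label{eq:light}
\mu(u)\ge\beta^*\quad\Longrightarrow\quad\eta_u^{\mu(u)}>0.
\end{equation}

All edges of a complete graph are heavy, so $a_1\ge2$ and $\beta^*\ge k-1$. Put
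\[
d_0:=n-a_k,\qquad d_1:=\beta^*+a_1-1\in\{d_0-1,d_0\}.
\]
The graph $T_{k-1}(d_1)$ has parts of sizes $a_1,\dots,a_{k-2},a_1-1$, so its maximum degree is $\beta^*$. Degrees in a Tur\'an graph differ by at most one. Hence any graph with $d\ge d_1$ vertices and at least $t_{k-1}(d)$ edges has maximum degree at least $\beta^*$. Also $\ell_2^\mu(d)\le t_{k-1}(d)$ for $\mu\le d$. So~\eqref{eq:light} gives
\begin{equation}\label{eq:link}
d(u)\ge d_1\quad\Longrightarrow\quad e(N(u))<t_{k-1}(d(u)).
\end{equation}

For $d\ge0$, let $\varphi(d):=t_{k-1}(d)+d(n-d)=\ell_2^{k-1,d}(n)$. By~\eqref{eq:shift} and~\eqref{eq:mstar}, $\varphi$ decreases for $d\ge d_0$, and
\begin{equation}\label{eq:phi}
\varphi(d_0+1)<e=\varphi(d_0)-m^*,\qquad \varphi(d_0-1)=\varphi(d_0)+a_1-a_k-1.
\end{equation}
Let $\Delta$ be the maximum degree of $G$. If $\Delta\ge d_1$, then $e<\varphi(\Delta)$ by~\eqref{eq:maxdeg} and~\eqref{eq:link}. Hence $\Delta\le d_0$. It also follows that $a_1>a_k$, since otherwise $e=\varphi(d_0)$ and $G$ has average degree $d_0$. Thus $\varphi(d_1)\ge e$.

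For $H=G$, identity~\eqref{eq:next} reads
\[
\Lambda^{\mu+1}(G)-\Lambda^\mu(G)=\pi_{r-3}^\mu\bigl(e-\varphi(\mu+c^\mu+1)\bigr).
\]
The number $\mu+c^\mu+1$ equals $d_1$ for $\mu=\beta^*-1$ and exceeds $d_0$ for $\mu\ge\beta^*$. Since $\Lambda^{\beta^*}(H^*(n,e))=0$, we obtain
\[
\Lambda^{\beta^*-1}(G)\ge\Lambda^{\beta^*}(G)=h_r(n,e)-K_r(G)<\Lambda^{\beta^*+1}(G)<\Lambda^{\beta^*+2}(G)<\cdots.
\]
We have not yet used $K_r(G)\le h_r(n,e)$. So all of (iii) holds for every $\beta\ge\beta^*-1$.

As $\Delta\le d_0$, we have $z_u^\mu\ge1$ for all $u$ and all $\mu\ge\beta^*$. So $\eta_u^\mu$ decreases strictly in this range. Let $\beta\ge\beta^*-1$ be least such that $\eta_u^{\beta+1}<0$ for all $u$. Then $\eta_u^\beta<z_u^\beta$ by~\eqref{eq:shift}, and (i) follows from~\eqref{eq:light}. If $\beta\ge\beta^*$, then the minimality of $\beta$ completes the proof of (ii).

Suppose that $\beta=\beta^*-1$. For $d_1\le d\le d_0$ we have $\ell_2^{\beta^*}(d)=t_{k-1}(d)$. So~\eqref{eq:link} and $\eta_u^{\beta^*}<0$ imply that $d(u)<d_1$, that is, $z_u^\beta\ge1$.

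Finally, let $u$ have degree $\Delta$, and suppose that $\eta_u^\beta<0$. By~\eqref{eq:del} and Lemma~\ref{lem:key}(ii),
\begin{equation}\label{eq:pos}
\Lambda^\mu(G-u)>\Lambda^\mu(G)\ge0\qquad\text{for }\mu\in\{\beta^*-1,\beta^*\}.
\end{equation}
Every degree in $H^*(n,e)$ is at least $n-a_1-m^*$, and hence so is $\Delta$. By~\eqref{eq:phi}, the number
\[
\eta^{k-1,d}(G-u)=\varphi(d)-d-e+\Delta
\]
is therefore non-negative for $d=d_0-1$ and negative for $d=d_0+1$. So for some $d\in\{d_0-1,d_0\}$ we have $0\le\eta^{k-1,d}(G-u)<z^{k-1,d}(G-u)$. Lemma~\ref{lem:key}(i) and~\eqref{eq:two} now give $\Lambda^\mu(G-u)\le0$ for $\mu=d-\lfloor d/(k-1)\rfloor$. This $\mu$ is $\beta^*-1$ or $\beta^*$, contradicting~\eqref{eq:pos}.
\end{proof}

\section{Finishing the proof of Theorem~\ref{thm:main}}\label{sec:finish}

From now on, symbols without a superscript refer to the level $(k-2,\beta)$. Thus $c\ge1$ and $\lambda:=\pi_{r-3}>0$. By Lemma~\ref{lem:key}, every graph $H$ with $|H|<n$ and $\eta(H)_+\le z(H)$ satisfies
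\begin{align}
\psi(H)&\le\lambda\,\eta(H)_+, &&\text{with strict inequality if }\eta(H)<0,\label{eq:psi}\\
\Lambda(H)&\le-c\lambda\,\eta(H) &&\text{if }\eta(H)\ge0.\label{eq:end}
\end{align}
By Lemma~\ref{lem:beta}(i), if $x\in Y\subseteq N(u)$, then
\begin{equation}\label{eq:mono}
\eta(Y-x)=\eta(Y)-\beta+d(x,Y)\le\eta(Y).
\end{equation}
So every $Y\subseteq N(u)$ has $\eta(Y)\le\eta_u<z_u\le z(Y)$, and~\eqref{eq:psi} applies to it.

\begin{lemma}\label{lem:dense}
If $Y\subsetneq V$ and $\beta+2\le|Y|\le\beta+c+1$, then $e(Y)>\ell_2^{\beta+1}(|Y|)$.
\end{lemma}

\begin{proof}
Every subset $Y'$ of a neighbourhood has $\eta^{\beta+1}(Y')=\eta(Y')-z(Y')<0$. So, by~\eqref{eq:del} and Lemma~\ref{lem:key}(ii), deleting vertices from $G$ strictly increases $\Lambda^{\beta+1}$. Hence $\Lambda^{\beta+1}(Y)>0$.

Suppose that $j:=\eta^{\beta+1}(Y)\ge0$. We have $\ell_2^{\beta+1}(|Y|)\le t_{k-1}(|Y|)$ and $|Y|-\lfloor|Y|/(k-1)\rfloor\le\beta+1$. So induction and Lemma~\ref{lem:h} give
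\[
K_r(Y)\ge\ell_r^{\beta+1}(|Y|)-j\pi_{r-2}^{k-1,|Y|}\ge\ell_r^{\beta+1}(|Y|)-j\tau_{r-2}^{\beta+1}.
\]
This says that $\Lambda^{\beta+1}(Y)\le0$, a contradiction.
\end{proof}

\subsection{Deleting a non-neighbourhood}
Fix a vertex $v$ that maximises $\eta_v/z_v$. Written without an argument, $\eta$ and $z$ now mean $\eta_v$ and $z_v$. With $\rho:=\eta/z$, Lemma~\ref{lem:beta}(ii) gives
\[
0\le\rho<1,\qquad \eta_u\le\rho z_u\quad\text{for all }u\in V.
\]
Define
\[
R:=N(v),\quad U:=V\setminus R,\quad d:=|R|=\beta+c+1-z,\quad D:=|U|,\quad y:=c+1-D,\quad p:=e(U).
\]
For $u\in U$ let $X_u:=R\setminus N(u)$, and let $X:=\bigcup_{u\in U}X_u$. For $x\in R$ let $\gamma_x:=\beta-d(x,R)\ge0$. Finally, put
\[
\delta:=(c+1)z(G)-\eta(G),\qquad \theta:=z-\eta-\delta_+,\qquad w:=e(R)+Dd-e=\sum_{u\in U}|X_u|-p.
\]
Since $z(G)=z-D$ and $\ell_2(n)=\ell_2(d)+D\beta$, we have
\begin{equation}\label{eq:w}
w=yz-\eta-\delta.
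\end{equation}
Comparing the degree of $u\in U$ with that of $v$ gives
\begin{equation}\label{eq:zu}
z_u=z+|X_u|-d(u,U),\qquad \sum_{u\in U}z_u=Dz+w-p.
\end{equation}

Delete the vertices of $U$ in some order, and let $Y_u$ be the neighbourhood of $u$ at the time of its deletion. Put
\[
\Sigma:=\sum_{u\in U}\eta(Y_u)_+,\qquad \Omega:=\Sigma-c\eta-\delta_-,\qquad \xi:=K_r(R)-\ell_r(d)+\eta\pi_{r-2}.
\]
Then $\Lambda(R)=-c\lambda\eta-\xi$, so $\xi\ge0$ by~\eqref{eq:end}. By~\eqref{eq:next}, the minimum in Lemma~\ref{lem:beta}(iii) equals $\Lambda(G)-\lambda\delta_-$. So~\eqref{eq:del} and~\eqref{eq:psi} yield
\begin{equation}\label{eq:chain}
0\le h_r(n,e)-K_r(G)\le\Lambda(G)-\lambda\delta_-\le\lambda\Omega-\xi.
\end{equation}
Thus the integer $\Omega$ is non-negative, and Proposition~\ref{prop:main} will follow once we show that $\Omega=0$.

We have $\eta(Y_u)_+\le\rho z_u$. Summing, and using~\eqref{eq:w} and~\eqref{eq:zu}, we get
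\begin{equation}\label{eq:Omega}
0\le\Omega\le\rho\sum_{u\in U}z_u-c\eta-\delta_-=\rho(\theta-p)-(1-\rho)\delta_-.
\end{equation}
As $\rho\theta\le(1-\rho)\eta$, it follows that
\begin{equation}\label{eq:delta}
\delta_-\le\eta,\qquad\text{with strict inequality if }\rho p>0.
\end{equation}

Let $n_i$ be the number of triangles with exactly $i$ vertices in $U$, and let $\Sigma_0:=\sum_{u\in U}\eta(R\setminus X_u)$. By Lemma~\ref{lem:beta}(i) and~\eqref{eq:mono},
\begin{equation}\label{eq:book}
n_2+3n_3\le\beta p,\qquad \Sigma_0\le D\eta,\qquad \eta(R\setminus X_u)\le\eta-\gamma_x\quad\text{for }x\in X_u.
\end{equation}

\begin{lemma}\label{lem:order}
For every order of deletion, all $\eta(Y_u)$ are non-negative and
\begin{equation}\label{eq:Sigma}
\Sigma=\Sigma_0+\beta p-n_2-n_3.
\end{equation}
In particular, $\Omega$ does not depend on the order. Moreover,
\begin{equation}\label{eq:gamma}
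\gamma_x+\Omega\le\rho(\theta-1)\qquad\text{for all }x\in X.
\end{equation}
\end{lemma}

\begin{proof}
If $\rho=0$, then $\Sigma=\Omega=0$, so~\eqref{eq:chain} is tight. The strict form of~\eqref{eq:psi} then forces $\eta(Y_u)=0$ for every $u$ and every order. Deleting $u$ last gives $\eta(R\setminus X_u)=0$, and~\eqref{eq:gamma} follows from~\eqref{eq:book}.

Let $\rho>0$. If $X_u=\emptyset$, then $\eta(R\setminus X_u)=\eta>0$. Otherwise $z_u\ge z+1-p$. Delete $u$ last, and in~\eqref{eq:Omega} use the true contribution of $u$ in place of $\rho z_u$. For this order we obtain
\begin{equation}\label{eq:last}
0\le\Omega\le\rho(\theta-1)-\eta+\eta(R\setminus X_u)_+.
\end{equation}
Since $\rho(\theta-1)<\eta$, we again have $\eta(R\setminus X_u)>0$.

So in all cases $\eta(Y_u)\ge\eta(R\setminus X_u)\ge0$, by~\eqref{eq:mono}. The difference $\eta(Y_u)-\eta(R\setminus X_u)$ equals $\beta|Y_u\cap U|$ minus the number of edges of $Y_u$ that meet $U$. Summing over $u$ gives~\eqref{eq:Sigma}. For $\rho>0$, inequality~\eqref{eq:gamma} now follows from~\eqref{eq:last} and~\eqref{eq:book}.
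\end{proof}

\subsection{Removing the error term}
The next lemma completes the proof of Proposition~\ref{prop:main}. Its numbered statements are needed only in Section~\ref{sec:ext}.

\begin{lemma}\label{lem:zero}
We have $\Omega=0$. Moreover, the following hold.
\begin{itemize}
\item[(i)] If $\rho>0$, then $w\ge0$.
\item[(ii)] If $\rho=0$, then the ends of each edge in $U$ have exactly $\beta$ common neighbours in $R$.
\item[(iii)] If $r=3$, then $\gamma_x=0$ for all $x\in X$. If also $\rho p>0$, then $X$ is independent and $|R\setminus X|=\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\rho=0$, we have seen that $\Sigma=\Sigma_0=\Omega=0$ and that $\gamma_x=0$ on $X$. By~\eqref{eq:Sigma} and~\eqref{eq:book}, $n_3=0$ and $n_2=\beta p$, which gives (ii).

Suppose that $p=0$. Then $w\ge0$. By~\eqref{eq:w} and~\eqref{eq:delta}, either $y\ge1$, or $y=0$ and $\delta_-=\eta$. In both cases $D\eta\le c\eta+\delta_-$. Since $\Sigma=\Sigma_0$, \eqref{eq:book} gives $\Omega=0$ and $\gamma_x=0$ on $X$.

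So assume that $\rho>0$ and $p\ge1$. By~\eqref{eq:Omega} and~\eqref{eq:delta},
\begin{equation}\label{eq:small}
p+\Omega\le\theta<z,\qquad \eta+\delta>0.
\end{equation}
Hence $z>p\ge-w>-yz$, so $y\ge0$.

\begin{claim}\label{cl:indep}
If $r=3$ or $y\le3\Omega$, then $X$ is independent.
\end{claim}

\begin{proof}[Proof of Claim.]
Suppose that $xx'$ is an edge in $X$, and let $C:=N(x)\cap N(x')\cap R$. By~\eqref{eq:gamma},
\[
\gamma_x+\Omega\le\frac{\eta(z-1-\eta)}{z}<\frac{z-1}4.
\]
So $4(\gamma_x+\Omega)\le z-2$, and the same holds for $x'$. Therefore
\begin{equation}\label{eq:C}
|C|\ge2\beta-\gamma_x-\gamma_{x'}-d=\beta-c+z-1-\gamma_x-\gamma_{x'}\ge\beta-c+4\Omega+1.
\end{equation}
Apply Lemma~\ref{lem:key}(i) to $G[R]-xx'$ with $j=\eta+1$. Together with~\eqref{eq:chain}, this gives
\begin{equation}\label{eq:KC}
K_{r-2}(C)\le\pi_{r-2}+\xi\le\pi_{r-2}+\lambda\Omega.
\end{equation}
For $r=3$ this says that $|C|\le\beta-c+\Omega$, contradicting~\eqref{eq:C}.

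Let $r\ge4$, so $k\ge4$ and $y\le3\Omega$. From $d(x,R)\le d-1$ we get $z\le c+\gamma_x$, and~\eqref{eq:gamma} gives $\gamma_x<\eta$. Hence $p+\Omega\le\theta<c$. Put $\mu':=\beta+1-D=\beta-c+y$. By~\eqref{eq:C} we can choose $C'\subseteq C$ of size $\mu'+\Omega+1$. The set $C'\cup U$ omits $x$ and has $\beta+\Omega+2$ vertices, so Lemma~\ref{lem:dense} applies to it. Using $t_{k-2}(\beta+1)\ge t_{k-3}(\mu')+D\mu'$, we obtain
\begin{align*}
e(C')&\ge t_{k-2}(\beta+1)+(\Omega+1)(\beta+1)+1-D|C'|-p\\
&\ge t_{k-3}(\mu')+(\Omega+1)\mu'-(p-1).
\end{align*}
Let primes refer to the level $(k-3,\mu')$. We have just shown that $\eta'(C')\le p-1$. Since $\mu'\ge\beta-c$, we have $c'\ge c$ and $\tau'_s\ge\pi_s$. In particular $z'(C')=c'-\Omega>p$. So Lemma~\ref{lem:key}(i) gives
\[
K_{r-2}(C')\ge\tau'_{r-2}+(\Omega+1)\tau'_{r-3}-(p-1)\pi'_{r-4}>\pi_{r-2}+\lambda\Omega,
\]
where the last step uses $c'\pi'_{r-4}\le\tau'_{r-3}$, $p-1<c'$ and $\tau'_{r-3}\ge\lambda>0$. This contradicts~\eqref{eq:KC}.
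\end{proof}

Whenever $X$ is independent, put $W:=R\setminus X$ and $\gamma:=\beta-|W|$. The set $W$ is complete to $U$, and $U$ contains an edge, so $\gamma\ge0$. Each $x\in X$ has $N(x)\cap R\subseteq W$, so $\gamma_x\ge\gamma$. Also,
\begin{equation}\label{eq:exact}
\eta(R\setminus X_u)=\eta-\sum_{x\in X_u}\gamma_x.
\end{equation}

\medskip\noindent\textbf{Case 1.} $y\ge1$.

Here $w\ge\theta\ge1$ by~\eqref{eq:w}, so (i) holds. Counting as for~\eqref{eq:Sigma} gives
\[
\sum_{u\in U}\eta_u=\Sigma_0+2\beta p-2n_2-3n_3.
\]
Hence, by~\eqref{eq:book}, \eqref{eq:Sigma} and~\eqref{eq:zu},
\[
3\Sigma\le2\sum_{u\in U}\eta_u+\Sigma_0\le3D\eta+2\rho w.
\]
Since $\rho w\le y\eta+\delta_-$, this yields $\Omega\le(1-y/3)\eta$. So if $\Omega\ge1$, then $y\le2$.

If $r\ge4$ and $\Omega=0$, nothing remains to be proved. Otherwise Claim~\ref{cl:indep} applies. Then~\eqref{eq:Sigma}, \eqref{eq:exact} and $n_2\ge p|W|$ give
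\[
\Sigma\le D\eta-\sum_{u\in U}\sum_{x\in X_u}(\gamma_x-\gamma)-\gamma w.
\]
As $D\le c$, we conclude that $\Omega=0$ and that $\gamma_x=\gamma=0$ for all $x\in X$, as required.

\medskip\noindent\textbf{Case 2.} $y=0$.

We show that this case is impossible. By Claim~\ref{cl:indep}, $X$ is independent. By~\eqref{eq:w} and~\eqref{eq:small} we have $w<0$, so
\[
\sum_{uu'\in E(G[U])}\left(\frac{|X_u|}{d(u,U)}+\frac{|X_{u'}|}{d(u',U)}\right)\le p+w<p.
\]
Thus some edge $uu'$ has $|X_u|<d(u,U)$ and $|X_{u'}|<d(u',U)$. Then $z_u<z$, and so $\eta(R\setminus X_u)\le\rho z_u<\eta$. By~\eqref{eq:exact}, there is $x_0\in X_u$ with $\gamma_{x_0}>0$. Likewise $X_{u'}\ne\emptyset$. So each of $u,u'$ has at least two neighbours in $U$, and no single vertex meets all edges in $U$. In particular $\theta\ge p\ge3$, and~\eqref{eq:gamma} gives $\gamma\le\theta-2$. Therefore
\[
j:=|X|-w=c+1-z+\gamma+\eta+\delta\qquad\text{satisfies}\qquad 1\le j\le c-1.
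\]

Define a graph $G'$ on $V$ as follows. Keep $G[R]$. Make the $c$ vertices of $U-v$ independent and complete to $R$. Join $v$ to $W$ and to $j$ vertices of $U-v$. Then $G'$ has $e$ edges.

Put $\kappa:=K_{r-2}(W)$, and for $x\in X$ put $\kappa_x:=K_{r-2}(N(x)\cap R)\le\kappa$. Since $X$ is independent,
\begin{align}
K_r(G)&\ge K_r(R)+DK_{r-1}(R)-\sum_{u\in U}\sum_{x\in X_u}\kappa_x+p\kappa\notag\\
&\ge K_r(R)+DK_{r-1}(R)-\sum_{x\in X}\kappa_x+j\kappa=K_r(G').\label{eq:compare}
\end{align}
The graph $R':=G'[R\cup\{v\}]$ has $n-c$ vertices, and $\eta(R')=\eta+\gamma\le z-1=z(R')$. Delete $U-v$ from $G'$ and apply~\eqref{eq:del}, \eqref{eq:psi} and~\eqref{eq:end}. We get
\[
0\le\Lambda(G)\le\Lambda(G')=\Lambda(R')+j\psi(R')+(c-j)\psi(R)\le-(c-j)\lambda\gamma.
\]
So equality holds throughout, and also in~\eqref{eq:compare}. It follows that $\gamma=0$ and $\psi(R')=\psi(R)=\lambda\eta$. Since $\psi(R')=\psi(R)+\tau_{r-2}-\kappa$, we have $\kappa=\tau_{r-2}$. Now~\eqref{eq:psi} gives
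\[
\lambda\eta-\kappa+\kappa_{x_0}=\psi(R-x_0)\le\lambda(\eta-\gamma_{x_0})_+<\lambda\eta,
\]
so $\kappa_{x_0}<\kappa$. As $|W|=\beta$, Lemma~\ref{lem:beta}(i) shows that $x_0$ misses an end of every edge in $U$. Hence $x_0$ lies in at least two of the sets $X_u$. This makes the second inequality in~\eqref{eq:compare} strict, a contradiction.
\end{proof}

This completes the proof of Proposition~\ref{prop:main}, and thus of Theorem~\ref{thm:main}.

\section{The extremal graphs}\label{sec:ext}

Call an $(n,e)$-graph \emph{standard} if it is $k$-partite, or arises from a complete $(k-1)$-partite graph by putting triangle-free graphs into its parts. Here $k=k(n,e)$.

\begin{proposition}[\cite{LPS,LP}]\label{prop:known}
Let $3\le r\le k(n,e)$.
\begin{itemize}
\item[(i)] The standard $(n,e)$-graphs with $h_3(n,e)$ triangles are exactly the members of $\cH^*(n,e)$.
\item[(ii)] Every member of $\cH_1^*(n,e)\cup\cH_2^*(n,e)$ has exactly $h_r(n,e)$ copies of $K_r$.
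\end{itemize}
\end{proposition}

Part (i) is \cite[Proposition~1.5 and Corollary~4.4(i)]{LPS}, in the numbering of the journal version. Part (ii) for $r\ge4$ is \cite[Theorem~1.1 and Proposition~1.2]{LP}. We also need a simple count.

\begin{lemma}\label{lem:count}
Let $x$ be a vertex of degree $\mu$ in a graph $H$, and let $B:=V(H)\setminus N(x)$. Suppose that every edge lies in at most $\mu-c$ triangles, that $|B|\le c+1$, and that
\[
e(N(x))+\mu|B|-e(H)\le c+1-|B|.
\]
Then $B$ is independent.
\end{lemma}

\begin{proof}
The left-hand side is the number of non-adjacent pairs between $B$ and $N(x)$, minus $e(B)$. Take a maximal matching $M$ in $B$, and let $uu'\in M$ lie in $i$ triangles inside $B$. Then at least $c+i$ pairs between $\{u,u'\}$ and $N(x)$ are non-adjacent. Since $x$ is isolated in $B$, at most $|B|-2+i$ edges of $B$ meet $\{u,u'\}$. So the left-hand side is at least $|M|(c+2-|B|)$, which forces $M=\emptyset$.
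\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $3\le r\le k$. A member of $\cH_0^*(n,e)\setminus\cH_1^*(n,e)$ has added edges in at least two parts. Exactly $h_r(n,e)$ of its $r$-cliques use at most one added edge, and if $r\ge4$ then some $r$-clique uses two. So, by Proposition~\ref{prop:known}, it suffices to prove the following.
\begin{quote}
$(*)$ If $G$ is an $(n,e)$-graph with $K_r(G)=h_r(n,e)$, then $G$ is standard and $K_3(G)=h_3(n,e)$.
\end{quote}
We use induction on $n$ and then on $e$, for all $r$ at once. Thus, if $s\ge3$ and a smaller graph $H$ with at least $t_{s-1}(|H|)$ edges has the minimum number of $s$-cliques, then $H\in\cH^*(|H|,e(H))$. (For exactly $t_{s-1}(|H|)$ edges this is Tur\'an's theorem.) By Definition~\ref{def:fam} and Tur\'an's theorem for triangles, such a graph $H$ with $t_q(|H|)$ edges is $T_q(|H|)$.

\medskip\noindent\textbf{Case 1.} \emph{$G$ has a heavy edge $xx'$.}

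Equality in~\eqref{eq:heavy} shows that $xx'$ lies in exactly $\beta^*$ triangles and that $G_0:=G-xx'$ is extremal. So $G_0\in\cH^*(n,e-1)$, and $K_3(G)=h_3(n,e-1)+\beta^*=h_3(n,e)$. If $e-1=t_{k-1}(n)$, then $G_0=T_{k-1}(n)$ and $G$ is standard.

Otherwise there are two possibilities for the pair $(n,e-1)$. Either it has part sizes $a_1,\dots,a_k$ and $m^*+1$ missing edges, or $m^*=a_{k-1}-a_k$ and it has part sizes $a_{k-1}+1,a_1,\dots,a_{k-2},a_k-1$ and no missing edge. What follows applies to both.

Suppose that $G_0\in\cH_0^*(n,e-1)$. Then $G_0$ is a complete $(k-1)$-partite graph with triangle-free graphs put into parts of size at most $a_{k-1}+a_k=n-\beta^*$. If $xx'$ formed a triangle inside its part, it would lie in more than $\beta^*$ triangles. So $G$ is standard.

Suppose that $G_0\in\cH_2^*(n,e-1)\setminus\cH_0^*(n,e-1)$. Then $G_0$ has parts $A_1,\dots,A_k$ of sizes $a_1,\dots,a_k$. Its $m^*+1$ missing edges join $A_k$ to at least two other parts, all of size $a_{k-1}$, and each vertex of $A_k$ misses edges to at most one part. In particular $a_k\ge2$. Now any two vertices in the same part have more than $\beta^*$ common neighbours:
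\begin{itemize}
\item in $A_k$ they have at least $n-a_k-m^*-1\ge n-a_{k-1}-1$, by~\eqref{eq:mstar};
\item in a part of size $a_{k-1}+1$ they have $n-a_{k-1}-1$;
\item any other part $A_i$ is complete to the $\beta^*$ vertices outside $A_i\cup A_k$ and to some vertex of $A_k$.
\end{itemize}
So $xx'$ joins different parts, and $G$ is $k$-partite.

\medskip\noindent\textbf{Case 2.} \emph{$G$ has no heavy edge.}

Sections~\ref{sec:initial} and~\ref{sec:finish} apply, and we keep their notation. Since $\Omega=0$, equality holds throughout~\eqref{eq:chain}. So $\beta\le\beta^*$ and $\xi=0$, and $\psi(R)=\lambda\eta$ because $Y_v=R$.

If $d\le\beta$, then $e(R)\le\ell_2(d)\le t_{k-2}(d)$ by~\eqref{eq:shift}, and so $t_{k-1}(n)<e\le t_{k-1}(n)-w$. Thus $w<0$, and Lemma~\ref{lem:zero}(i),(ii) give
\begin{equation}\label{eq:low}
d\le\beta\quad\Longrightarrow\quad d=\beta,\ \eta=0\text{ and }p\ge1.
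\end{equation}
By Lemma~\ref{lem:h}(i) and~\eqref{eq:low}, we have $e(R)\ge t_{k-2}(d)$ and
\begin{equation}\label{eq:Rext}
K_s(R)=\ell_s(d)-\eta\pi_{s-2}=h_s(d,e(R))
\end{equation}
for $s\in\{r-1,r\}$. If $r\ge4$, then by induction~\eqref{eq:Rext} holds for $s=3$ too.

Now take $3$ as the clique size in the definitions of $\Lambda$ and $\psi$. Then $\psi(H)=\eta(H)$ for all $H$, and $\Lambda(R)=-c\eta$. By~\eqref{eq:del} and Lemma~\ref{lem:order}, we get $\Lambda(G)-\delta_-=\Omega=0$. As $\beta\le\beta^*$, Lemma~\ref{lem:beta}(iii) gives $K_3(G)=h_3(n,e)$. The choices of $\beta$ and $v$ do not depend on $r$, so we may assume that $r=3$. It remains to show that $G$ is standard.

\smallskip\noindent\emph{Suppose that $z=1$.}
Then $\eta=\delta_-=0$, $d=\beta+c$ and $e(R)=t_{k-1}(d)$. So $G[R]=T_{k-1}(d)$ by~\eqref{eq:Rext}. Since $z_u\ge z$ for all $u$, \eqref{eq:zu} and~\eqref{eq:w} give $0\le w\le y=c+1-D$. By Lemma~\ref{lem:count}, applied to $v$ in $G$, the set $U$ is independent. Hence $G$ is $k$-partite.

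\smallskip\noindent\emph{Suppose that $X=\emptyset$,} so that $U$ is complete to $R$.
If $p=0$, then $d>\beta$ by~\eqref{eq:low}, and so $k(d,e(R))=k-1$. The graph $G[R]$ is standard, by induction if $k\ge4$ and because it is triangle-free if $k=3$. Hence so is $G$. If $p\ge1$, then Lemma~\ref{lem:beta}(i) and~\eqref{eq:low} show that $d=\beta$, that $\eta=0$ and that $U$ is triangle-free. By~\eqref{eq:Rext}, $G[R]=T_{k-2}(\beta)$. So $G$ is again standard.

\smallskip\noindent\emph{Suppose finally that $z\ge2$ and $x\in X$.}
By Lemma~\ref{lem:zero}(iii), the set $Q:=N(x)\cap R$ has size $\beta$. So $B:=R\setminus Q$ has size $c+1-z$. We apply Lemma~\ref{lem:key}(i) with $s=3$ to three modifications of $G[R]$, and compare with~\eqref{eq:Rext}.
\begin{itemize}
\item Deleting $x$, with $j=\eta$, gives $e(Q)\le\tau_2$.
\item Adding a non-adjacent twin of $x$, with $j=\eta$, gives $e(Q)\ge\tau_2$.
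\item Deleting any edge, with $j=\eta+1$, shows that it lies in at most $\pi_1=\beta-c$ triangles of $G[R]$.
\end{itemize}
Hence $e(Q)+\beta|B|-e(R)=\eta<c+1-|B|$. By Lemma~\ref{lem:count}, applied to $x$ in $G[R]$, the set $B$ is independent. So exactly $\eta$ pairs between $B$ and $Q$ are non-adjacent. All degrees in $G[Q]$ are at most $\pi_1$, and therefore
\[
K_3(R)\ge K_3(Q)+|B|\tau_2-\eta\pi_1.
\]
By~\eqref{eq:Rext} we get $K_3(Q)\le\tau_3$, so $G[Q]=T_{k-2}(\beta)$. If $p=0$, then $G$ is $k$-partite.

Let $p\ge1$. We claim that $Q$ is complete to $V\setminus Q$. If $\rho>0$, this follows from Lemma~\ref{lem:zero}(iii), which shows that $Q=R\setminus X$ and that $X$ is complete to $Q$. If $\rho=0$, then $\eta=0$, so $B$ is complete to $Q$. Each vertex of $Q$ has at most $\beta-c+|B|<\beta$ neighbours in $R$, so it is not in $X$. This proves the claim. As $|Q|=\beta$, Lemma~\ref{lem:beta}(i) shows that $V\setminus Q$ is triangle-free. So $G$ is standard, which proves $(*)$.
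\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Consequences}
Letting $n\to\infty$ in Theorem~\ref{thm:main} gives a combinatorial proof of the clique density theorem~\cite{Razborov,Nikiforov,Reiher}. The single graph $H^*(n,e)$ minimises the numbers of cliques of all sizes at once. By Theorem~\ref{thm:ext}, so does every $(n,e)$-graph that minimises $K_r$ for one $r$ with $4\le r\le k(n,e)$.

\subsection{Extensions}
It is natural to ask for an exact version of the results in~\cite{MWZ,LLZ}, where the number of $s$-cliques is prescribed for some $s\ge3$. Our argument uses the number of edges through~\eqref{eq:w} and~\eqref{eq:zu}, and does not address that problem.

\begin{thebibliography}{99}

\bibitem{Bollobas} B.~Bollob\'as, \emph{On complete subgraphs of different orders}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 19--24.

\bibitem{Erdos55} P.~Erd\H{o}s, \emph{Some theorems on graphs}, Riveon Lematematika \textbf{9} (1955), 13--17.

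\bibitem{Erdos70} P.~Erd\H{o}s, \emph{On the graph theorem of Tur\'an} (in Hungarian), Mat. Lapok \textbf{21} (1970), 249--251.

\bibitem{Fisher} D.~C.~Fisher, \emph{Lower bounds on the number of triangles in a graph}, J. Graph Theory \textbf{13} (1989), 505--512.

\bibitem{Goodman} A.~W.~Goodman, \emph{On sets of acquaintances and strangers at any party}, Amer. Math. Monthly \textbf{66} (1959), 778--783.

\bibitem{KLPS} J.~Kim, H.~Liu, O.~Pikhurko and M.~Sharifzadeh, \emph{Asymptotic structure for the clique density theorem}, Discrete Analysis (2020), arXiv:1906.05942.

\bibitem{LLZ} H.~Li, H.~Liu and Y.~Zhang, \emph{A higher-order clique density theorem}, arXiv:2607.06545 (2026).

\bibitem{LPS} H.~Liu, O.~Pikhurko and K.~Staden, \emph{The exact minimum number of triangles in graphs with given order and size}, Forum Math. Pi \textbf{8} (2020), e8; arXiv:1712.00633.

\bibitem{LP} X.~Liu and O.~Pikhurko, \emph{A note on extremal constructions for the Erd\H{o}s--Rademacher problem}, Combin. Probab. Comput. \textbf{34} (2025), 52--62; arXiv:2311.18753.

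\bibitem{LS76} L.~Lov\'asz and M.~Simonovits, \emph{On the number of complete subgraphs of a graph}, Proc. Fifth British Combinatorial Conference (Aberdeen, 1975), Utilitas Math., 1976, 431--441.

\bibitem{LS83} L.~Lov\'asz and M.~Simonovits, \emph{On the number of complete subgraphs of a graph II}, Studies in Pure Mathematics, Birkh\"auser, 1983, 459--495.

\bibitem{MWZ} J.~Ma, T.~Wang and T.~Zhu, \emph{On clique-to-clique densities}, arXiv:2606.31967 (2026).

\bibitem{Nikiforov} V.~Nikiforov, \emph{The number of cliques in graphs of given order and size}, Trans. Amer. Math. Soc. \textbf{363} (2011), 1599--1618.

\bibitem{PR} O.~Pikhurko and A.~Razborov, \emph{Asymptotic structure of graphs with the minimum number of triangles}, Combin. Probab. Comput. \textbf{26} (2017), 138--160.

\bibitem{Razborov} A.~Razborov, \emph{On the minimal density of triangles in graphs}, Combin. Probab. Comput. \textbf{17} (2008), 603--618.

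\bibitem{Reiher} C.~Reiher, \emph{The clique density theorem}, Ann. of Math. \textbf{184} (2016), 683--707.

\bibitem{Turan} P.~Tur\'an, \emph{On an extremal problem in graph theory} (in Hungarian), Mat. Fiz. Lapok \textbf{48} (1941), 436--452.

\bibitem{Zykov} A.~A.~Zykov, \emph{On some properties of linear complexes} (in Russian), Mat. Sbornik \textbf{24} (1949), 163--188.

\end{thebibliography}

\end{document}
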